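\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{ther}{Theorem}
\renewcommand{\thether}{\Alph{ther}}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\theoremstyle{remark}
\newtheorem*{definition}{Definition}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}

\title{Whitney's Extension Problem in Definably Complete Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Fefferman's finiteness principle for $C^{m,\omega}$ holds, with definable solutions and universal constants, in every definably complete expansion of an ordered field, and we give a first-order criterion for the existence of definable $C^m$ solutions. No tameness is assumed. In particular, in every expansion of the real field, a definable function with a $C^m$ extension has a definable one. The main tool is a mollifier given by a first-order formula.
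\end{abstract}

\maketitle

\section*{Introduction}

\noindent
Whitney's extension problem \cite{W} asks which functions on a subset of $\R^n$ are restrictions of $C^m$ functions. It was solved by Fefferman \cite{F1,F2,F3}. The core of the solution is a \emph{finiteness principle}, first proved for $C^{1,\omega}$ by Brudnyi and Shvartsman \cite{BS}: an extension of controlled norm exists as soon as one exists from every subset of a certain bounded size. The proofs sum over infinite families of dyadic cubes, so the extension they produce need not share any geometric property of the data. One is led to ask:
\begin{quote}
{\it If the data are definable in an expansion $\mathfrak R$ of an ordered field $R$, can the extension be chosen definable in $\mathfrak R$?}
\end{quote}
For Lipschitz maps, Aschenbrenner and Fischer \cite{AF} showed that the answer is yes whenever $\mathfrak R$ is {\bf definably complete}, that is, whenever non-empty bounded definable subsets of $R$ have suprema.

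For higher smoothness the literature assumes much more. In o-minimal structures, definable Whitney fields have definable extensions \cite{KP,Th}. For functions, the question was raised in the semialgebraic case by Bierstone and Milman, and for linear systems by Fefferman and Koll\'ar (see \cite{BC,FK}). Positive answers, all semialgebraic or o-minimal, are available for $C^1$ \cite{AT}, for $C^{1,\omega}$ \cite{PR}, in the plane \cite{FL2}, on curves \cite{BC}, and with a loss of derivatives \cite{BCM}. Beyond o-minimality, even the fact that closed definable sets are zero sets of definable $C^m$ functions has been proved under hypotheses such as d-minimality \cite{MT,FuK}.

We prove that definable completeness is enough, in all dimensions and for all orders. Let $\cP$ be the space of polynomial maps $R^n\to R^D$ of degree $\le m$, and let $J_xF\in\cP$ be the Taylor polynomial of $F$ at $x$. A {\bf bundle} $H$ assigns to each $x\in R^n$ a coset $H(x)$ of a subspace $I(x)\subseteq\cP$ which is closed under $P\mapsto J_x(\chi P)$ for all scalar polynomials $\chi$. A {\bf section} of $H$ is a $C^m$ map $F$ with $J_xF\in H(x)$ for all $x$. Thus the extensions of a function, and the solutions of a system $A(x)F(x)=b(x)$, are the sections of a bundle. A {\bf modulus} is an increasing function $\omega\colon R^{>0}\to R^{>0}$ with $\omega(0^+)=0$, $\omega(1)=1$ and $\omega(r)/r$ decreasing. We let $\|F\|_{m,\omega}$ be the supremum of all $|\partial^\alpha F(x)|$ with $|\alpha|\le m$ and all $|\partial^\alpha F(x)-\partial^\alpha F(y)|/\omega(|x-y|)$ with $|\alpha|=m$.

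\begin{ther}\label{A}
For all $m,n,D$ there are natural numbers $k$ and $C$ with the following property. Let $\mathfrak R$ be definably complete, $H$ a definable bundle, and $\omega$ a definable modulus. Suppose that for every set $S$ of at most $k$ points there is a definable $F_S$ with $\|F_S\|_{m,\omega}\le1$ and $J_xF_S\in H(x)$ for $x\in S$. Then $H$ has a definable section $F$ with $\|F\|_{m,\omega}\le C$.
\end{ther}

If $R=\R$, the maps $F_S$ need not be definable. Hence the definable and the ordinary trace norms agree up to a constant depending only on $m$ and $n$. For normalized moduli this includes a conjecture of Parusi\'nski and Rainer \cite{PR}, made for $m=1$ and o-minimal $\mathfrak R$. For the class $C^m$ we have the following criterion, where $k$ is as above and $l=k^2$.

\begin{ther}\label{B}
Let $\mathfrak R$ be definably complete, and let $H$ be a definable bundle with $H(x)=\cP$ outside a bounded set. Then $H$ has a definable section if and only if
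$$\exists M\ \forall\eps_1>0\ \exists r_1>0\ \cdots\ \forall\eps_l>0\ \exists r_l>0$$
such that every set $S$ of at most $k$ points carries polynomials $P_y\in H(y)$ satisfying, for $y,z\in S$ and $|\alpha|\le m$,
$$|\partial^\alpha P_y(y)|\le M,\qquad |\partial^\alpha(P_y-P_z)(y)|\le\eps_i|y-z|^{m-|\alpha|}\ \text{ whenever }|y-z|\le r_i.$$
\end{ther}

\begin{corollary*}
In every expansion of the real field, every definable bundle which has a section has a definable section.
\end{corollary*}

In a definably complete field one cannot in general integrate, sum series, or decompose into cells, and definable functions may be nowhere continuous. What replaces these tools is the following result, which is our main contribution. It says that the estimates of convolution with a smooth kernel can be achieved by first-order means. A {\bf gauge} is a definable $1$-Lipschitz function $\delta\colon R^n\to R^{\ge0}$.

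\begin{ther}\label{C}
Let $\mathfrak R$ be definably complete, $\delta$ a gauge, and $f\colon\{\delta>0\}\to R$ a definable function which is bounded on each ball $B(x,\delta(x))$. Then there is a definable $C^m$ function $g$ on $\{\delta>0\}$ such that
$$\delta(x)^{|\alpha|}\,|\partial^\alpha(g-P)(x)|\le C\sup_{B(x,\delta(x))}|f-P|$$
for all $x$ in this set, all $|\alpha|\le m$ and all polynomials $P$ of degree $\le m$. Here $C$ is a natural number depending only on $m$ and $n$.
\end{ther}

In all three theorems the solution is obtained from the data by one first-order formula, which does not depend on $\mathfrak R$. So the theorems hold uniformly in definable families.

The proof of Theorem~\ref{C} rests on a dichotomy. We follow the upper envelope of $f$ to smaller and smaller scales. As long as it approaches polynomials quickly, it supplies the jets we need. Where it fails to do so, the roughness of $f$ defines a hypersurface nearby, and there we can use induction on the dimension. Given Theorem~\ref{C}, our proof of Theorem~\ref{A} adapts ideas of Fefferman \cite{F1,F2}: the convex sets $\Gamma$ and $\sigma$, monotone labels, and two-term moduli. We also use the language of transversality from \cite{CFIK}. The classical vector-valued finiteness principle is in \cite{FL1}. We do not assume these classical theorems.

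\subsection*{Organization of the paper}
Section~\ref{S1} contains preliminaries and the statement on which we induct. Section~\ref{S2} constructs hypersurfaces and cutoff functions, and Section~\ref{S3} proves the dichotomy. In Section~\ref{S4} we prove Theorem~\ref{C} and deduce Whitney's theorem on jets and the zero set property. Theorems~\ref{A} and \ref{B} are proved in Sections~\ref{S5} and \ref{S6}.

\subsection*{Conventions and notations}
From now on $\mathfrak R$ is definably complete, and definitions may use parameters. Balls $B(x,r)$ are open and Euclidean. A {\bf constant} is a positive rational depending only on dimensions, orders of smoothness, and constants chosen earlier. We write $a\ls b$ or $a=O(b)$ if $|a|\le Cb$ for a constant $C$. We put
$$\|g\|_{m;x,r}=\max_{|\alpha|\le m}\ r^{|\alpha|}\sup_{B(x,r)}|\partial^\alpha g|,$$
and write $T^j_xg$ for the Taylor polynomial of degree $j$ of $g$ at $x$. The supremum of an empty set of radii is $0$.

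\section{Preliminaries}\label{S1}

\subsection{Definable completeness}
We use the following facts from \cite{Mi,AF}. The field $R$ is real closed. A monotone definable family of non-empty closed bounded sets has a common point. A non-empty closed bounded definable set has a lexicographically least point; all definable choices below are made in this way. A continuous definable function on such a set is uniformly continuous and attains its extrema. Hence the mean value theorem and Taylor's formula hold for definable functions. Finally, we need the definable Helly theorem of \cite{AF}: \emph{a definable family of closed bounded convex subsets of $R^N$, any $N+1$ of which meet, has a common point.}

Our first lemma replaces geometric series.

\begin{lemma}\label{sum}
Let $u$ be a definable function on an interval in $R^{>0}$ and $\gamma\ne0$ an integer. Suppose $|u(r)-u(s)|\le Mr^\gamma$ whenever $r/2\le s\le r$. Then $|u(r)-u(s)|\le2M\max(r^\gamma,s^\gamma)$ for all $r,s$. If $\gamma>0$ and the interval has left endpoint $0$, then $u(0^+)$ exists.
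\end{lemma}
\begin{proof}
Let $\gamma>0$ and fix $s$. If the bound fails for some $r>s$, take such an $r$ less than twice the infimum of all of them. Then $r>2s$, and the bound holds at $r/2$. So $|u(r)-u(s)|\le Mr^\gamma+2M(r/2)^\gamma\le 2Mr^\gamma$, a contradiction. For $\gamma<0$, fix $r$ and argue likewise with $s$ and $2s$. The limit is a common point of the closures of the sets $u((0,r))$.
\end{proof}

The second is the usual lemma of Hestenes.

\begin{lemma}\label{limit}
Let $Z$ be relatively closed in an open set $O$, let $g$ be $C^m$ on $O\setminus Z$, and for $z\in Z$ let $F_z$ be $C^m$ near $z$. Put $g^\alpha=\partial^\alpha g$ off $Z$ and $g^\alpha(z)=\partial^\alpha F_z(z)$ on $Z$. If $g^\alpha(x)-\partial^\alpha F_z(x)=o(|x-z|^{m-|\alpha|})$ as $x\to z$, for all $z\in Z$ and $|\alpha|\le m$, then $g^0$ is $C^m$ on $O$ with derivatives $g^\alpha$.
\end{lemma}
\begin{proof}
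At $z\in Z$, each $g^\alpha$ is continuous, and for $|\alpha|<m$ it has the same differential as $\partial^\alpha F_z$.
\end{proof}

\subsection{The inductive statement}
Let $\delta$ be a gauge, $\Omega=\{\delta>0\}$ and $B_x=B(x,\delta(x))$. A {\bf datum} of class $C^N$ and distortion $K$, with values in $R^q$, consists of $\delta$ and the following definable objects:
\begin{enumerate}
\item Euclidean norms $|\cdot|_x$ on $R^q$ for $x\in\Omega$, with $K^{-1}|\cdot|_x\le|\cdot|_y\le K|\cdot|_x$ for $y\in B_x$;
\item a map $f\colon\Omega\to R^q$;
\item a $C^N$ map $\Theta\colon\bigcup_xB_x\times B_x\to R^q$ vanishing on the diagonal.
\end{enumerate}
We think of $f_x:=f(x)+\Theta(x,\cdot)$ as a smooth model of $f$ near $x$. We require that
$$E(x):=\sup_{B_x}|f-f_x|_x+\max_{\substack{|\alpha|,|\beta|\ge1\\|\alpha|+|\beta|\le N}}\delta(x)^{|\alpha|+|\beta|}\sup_{B_x\times B_x}|\partial_1^\alpha\partial_2^\beta\Theta|_x$$
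be finite for each $x\in\Omega$. The derivatives occurring here are called {\bf mixed}.

A {\bf rule} is a construction given by a formula in the language of ordered rings with symbols for its input. A rule may therefore be applied to all members of a definable family at once. It is {\bf local} if its output at $x$ depends only on the restriction of the datum to $B_x$.

\begin{proposition}\label{main}
For all $n,m,q$ there is $N>m$ such that for each constant $K$ there is a local rule assigning to every datum as above a $C^m$ map $g\colon\Omega\to R^q$ with
\begin{equation}\label{goal}
\delta(x)^{|\alpha|}\,|\partial^\alpha(g-f_x)(x)|_x\ls E(x)\qquad(x\in\Omega,\ |\alpha|\le m).
\end{equation}
\end{proposition}

We make three remarks. First, we may replace $\delta$ by $c\delta$ for a constant $c<1$. Thus local rules can be composed a bounded number of times. Second, $\|f_y-f_x\|_{N-1;x,\delta(x)}\ls E(x)$ for $y\in B_x$. So by using the gauge $\delta/4$ we can strengthen \eqref{goal} to
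\begin{equation}\label{ball}
\|g-f_x\|_{m;x,\delta(x)/2}\ls E(x),
\end{equation}
measured in $|\cdot|_x$. Third, suppose a datum is given only on a ball $B(x,\rho)$, with $\delta\le\rho/10$. Replacing $\delta$ by its minimum with half the distance to the complement, we can apply the rule. By locality, the output on $B(x,\rho/2)$ is unaffected by this truncation. In particular, \emph{two such partial data which agree on $B_y$ give the same output at $y$.}

The proof is by induction on $n$, the case $n=0$ being trivial.

\begin{lemma}\label{scalar}
For fixed $n$, it suffices to prove Proposition~\ref{main} for $q=1$ and all $m$.
\end{lemma}
\begin{proof}
We induct on $q$. Write $v=(v',v'')\in R^{q-1}\times R$ and complete the square:
$$|v|_x^2=(|v'|'_x)^2+w(x)^{-2}(v''-\xi(x)v')^2.$$
The norms $|\cdot|'_x$ and the numbers $w(x)$ have distortion $K$. Norm the linear forms on $R^{q-1}$ by $w(x)^{-1}$ times the dual of $|\cdot|'_x$. Evaluating $|\cdot|_y$ at $(v',\xi(x)v')$ shows that $\xi(y)-\xi(x)$ has norm $\ls1$ for $y\in B_x$.

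Let $N'$ be the class required for $q=1$. Apply \eqref{ball}, with order $N'$, to $(\xi,0)$ and to $(f',\Theta')$. This gives $\hat\xi$ and $g'$. Put $Z(y,z)=g'(z)-g'(y)-\Theta'(y,z)$ and
$$\tilde f=f''+\hat\xi\,(g'-f'),\qquad\tilde\Theta(y,z)=\Theta''(y,z)+\hat\xi(y)Z(y,z).$$
On $B(x,\delta(x)/2)$ we have
\begin{align*}
\tilde f-\tilde f_x&=(f''-f''_x)-\xi(x)(f'-f'_x)+O(w(x)E(x)),\\
\tilde\Theta&=(\Theta''-\xi(x)\Theta')+\xi(x)(g'(z)-g'(y))+(\hat\xi(y)-\xi(x))Z.
\end{align*}
The middle term of the second line has zero mixed derivatives. So the scalar datum $(\tilde f,\tilde\Theta)$, with gauge $\delta/2$ and the absolute value as norm, has $\tilde E\ls wE$. Let $g''$ be its output. Since $\tilde f_x=f''_x+\hat\xi(x)(g'-f'_x)$, the map $g=(g',g'')$ satisfies \eqref{goal}.
\end{proof}

For $q=1$ we may take all norms to be the absolute value.

\medskip
{\it Until the end of Section~\ref{S4.2}, we let $n\ge1$ and assume Proposition~\ref{main} in dimension $n-1$.}

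\section{Floors}\label{S2}

\noindent
A {\bf direction} is a unit vector $e$ with real algebraic coordinates, completed to a fixed orthonormal frame. We write $x=(x',x_e)\in R^{n-1}\times R$ in this frame. Fix any order of smoothness $N_1$.

\begin{definition}
Let $t$ be a gauge and $U\subseteq\{t>0\}$ definable. A {\bf floor} for $U$ consists of a direction $e$, a constant $c$, and a definable $C^{N_1}$ function $h$ on $\bigcup_{x\in U}B(x,ct(x))$, such that on each of these balls $h(y)$ depends only on $y'$ and
$$\|h-x_e\|_{N_1;x,ct(x)}\ls t(x).$$
A set is {\bf floored} if it is covered by a bounded number of sets with floors.
\end{definition}

The graph of $h$ is a smooth hypersurface within $O(t(x))$ of $x$, and it does not change as $x$ moves in direction $e$. All floors and cutoffs below are produced by rules whose output near $x$ depends only on the input within $O(t(x))$ of $x$. This is visible from the constructions and will not be repeated.

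We start with a one-sided form of McShane's envelope. Let $b\colon R^n\to[0,+\infty]$ be definable, $c\le1$ a constant and $L=4/c$. Put
$$\Delta_e(y)=\inf\big\{b(a)+y_e-a_e+L|y'-a'|:a_e\le y_e\big\}.$$

\begin{lemma}\label{depth}
Suppose $\rho>0$ and $b>2\rho$ on $B(x,c\rho)$.
\begin{enumerate}
\item If $\inf_a(b(a)+|x-a|)\le\rho$, then $\Delta_e(x)\le\frac43\rho$ for some $e$ from a finite set of directions depending only on $c$.
\item If $\Delta_e(x)\le\frac74\rho$, then on $B(x,\rho/20L)$ we have $\Delta_e<\frac{19}{10}\rho$ and $\Delta_e(y)=y_e-\varphi(y')$ with $\varphi$ an $L$-Lipschitz function.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take $a$ with $b(a)+|x-a|\le\frac54\rho$, and $e$ within $1/15L$ of $(x-a)/|x-a|$.

For (2), let $y$ be in the ball, and let $a$ contribute a value $<2\rho$ to $\Delta_e(y)$. Then $|a-x|\ge c\rho$ and $|a'-x'|\le0.52\,c\rho$. Hence $a_e\le x_e-c\rho/2$, and such an $a$ is admissible for every point of the ball. Taking $y=x$ gives $\Delta_e\le\frac74\rho+(1+L)\rho/20L$ on the ball. So we may put $\varphi(y')=\sup\{a_e-b(a)-L|y'-a'|:a_e\le x_e-c\rho/2\}$.
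\end{proof}

\begin{lemma}\label{wall}
Let $A\subseteq R^n$ be definable.
\begin{enumerate}
\item If $\rho$ is a $10^{-3}$-Lipschitz gauge and $c\le1$ is a constant, then the set $\{x:0<c\rho(x)\le\dist(x,A)\le\rho(x)\}$ is floored with respect to $\rho$.
\item If $t$ is a gauge, there is a definable $C^{N_1}$ function $\chi\colon\{t>0\}\to[0,1]$ with $|\partial^\alpha\chi|\ls t^{-|\alpha|}$ for $|\alpha|\le N_1$, which equals $1$ near each point of $A\cap\{t>0\}$ and has support in $\bigcup_{a\in A}B(a,t(a))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b=0$ on $A$ and $b=+\infty$ elsewhere. Consider $x$ with $\dist(x,A)\ge c\rho(x)>0$ and $\Delta_e(x)\le\frac74\rho(x)$. Take $\varphi$ from Lemma~\ref{depth}, and put $\rho^*(y')=\rho(y',\varphi(y'))$. Apply Proposition~\ref{main} in dimension $n-1$ to $f=(\varphi,\rho^*)$, with $\Theta=0$ and gauge $c'\rho^*$ for a small constant $c'$. We get smooth functions $(h,\hat\rho)$ within $O(Lc'\rho)$ of $(\varphi,\rho^*)$, with a constant independent of $c'$. Their derivatives of order $j\ge1$ are $\ls\rho^{1-j}$. By locality, their values at a point $y$ near $x$ do not depend on $x$. So $h$ is a floor for the set of these $x$, and (1) follows from Lemma~\ref{depth}(1).

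For (2), take $\rho=10^{-3}t$ and $c=1/2$. Choose $c'$ so that $u=(y_e-h)/\hat\rho$ is within $1/20$ of $\Delta_e/\rho$. Let $\sigma\colon R\to[0,1]$ be a fixed piecewise polynomial $C^{N_1}$ function, equal to $1$ below $1.4$ and to $0$ above $1.6$. On the set where $\dist(\cdot,A)>\rho/2>0$, put $\psi_e=\sigma(u)$ if $\Delta_e\le\frac74\rho$, and $\psi_e=0$ otherwise. By Lemma~\ref{depth}(2), a point with $\Delta_e\ge\frac74\rho$ is not a limit of points with $\Delta_e\le1.7\rho$. So $\psi_e$ vanishes near such a point, and is smooth everywhere on its domain. The function $\chi=1-\prod_e(1-\psi_e)$ equals $1$ where $\dist(\cdot,A)\le\rho$, and $0$ where $\dist(\cdot,A)\ge2\rho$. Extend it by $1$.
\end{proof}

\section{Upper Envelopes}\label{S3}

\subsection{Amplitudes}
Fix $\nu\ge3$ and a scalar datum of class $C^N$ with $N>\nu$. Let $\cQ$ be the space of polynomials of degree $<\nu$ in each variable. For $0<u\le r$ put
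$$\dev(g;x,r,u)=\sup\Big\{\big|\sup_{B(y,u)}g\big|:B(y,u)\subseteq B(x,r)\Big\}.$$
This is the size of the upper envelope of $g$ at resolution $u$. It does not increase if the ball shrinks or $u$ grows.

Let $\mu(x,r)$ be $r^{\nu+1}$ times the supremum of $|\partial_1^\alpha\partial_2^\beta\Theta|$ on $B(x,r)^2$ over $|\alpha|=1$ and $|\beta|=\nu$. For $y\in B(x,r)$, the function $\Theta(y,\cdot)-\Theta(x,\cdot)$ is within $O(\mu(x,r))$ of an element of $\cQ$ on $B(x,r)$. With a large constant $\Lambda$, define the {\bf amplitude}
$$a(x,r,u)=\Lambda\mu(x,r)+\inf_{Q\in\cQ}\dev(f-\Theta(x,\cdot)-Q;x,r,u).$$
Then
\begin{equation}\label{mono}
a(y,r',u')\le2a(x,r,u)\quad\text{if }B(y,r')\subseteq B(x,r)\text{ and }u\le u'\le r'.
\end{equation}

\begin{lemma}\label{norming}
Let $u/r$ be at most a small constant. Suppose $\dev(g_i;x,r,u)\le a$ for $i=1,2$, and $|g_1-g_2-P|\le a$ on $B(x,r)$, where $P\in\cQ$. Then $|P|\ls a$ on $B(x,r)$.
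\end{lemma}
\begin{proof}
On each ball of radius $u$ in $B(x,r)$, the number $\sup g_1-\sup g_2$ lies between $\inf P-a$ and $\sup P+a$. Hence $\sup|P|\le3a+2u\sup|\nabla P|$ on $B(x,r)$. Now use $\sup|\nabla P|\ls r^{-1}\sup|P|$.
\end{proof}

In particular the infimum defining $a(x,r,u)$ is attained on a closed bounded set. For its least element $Q$, we call $\Theta(x,\cdot)+Q$ the {\bf best model} for $(x,r,u)$. Given small constants $\kappa$ and $\theta$, write $a(y,r)=a(y,r,\kappa r)$. The ball $B(y,r)$ is {\bf calm} if
$$a(y,\theta r)\le\theta^{\nu-1}a(y,r).$$

\subsection{Roughness produces floors}

\begin{proposition}\label{rough}
There are constants $\theta,\kappa,\Lambda,\lambda$, depending only on $n$ and $\nu$, with the following property. Let $t\le\delta/2$ be a gauge and $\eps<\lambda$ a constant. Consider the points $x\in\{t>0\}$ for which some ball $B(y,r)$ with
$$\eps t(x)\le r\le\lambda t(x),\qquad|y-x|\le\theta r/4$$
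is not calm. The set of these points is floored.
\end{proposition}
\begin{proof}
We choose $\theta$ small, then $\kappa$ and $1/\Lambda$ much smaller than $\theta^{\nu+1}$, and put $\lambda=c=\kappa\theta/100$. Implied constants in the estimates of this proof depend only on $n$ and $\nu$.

For each radius $r$ in question, one of boundedly many gauges $s=2^{-j}\lambda t$ satisfies $2s(x)\le r\le4s(x)$. Fix such a gauge $s$. For $0\le i\le6$ let $a_i(y)$ and $F_i^y$ be the amplitude and the best model for $(y,4^{-i}s(y),2^{i+2}\kappa s(y))$. By \eqref{mono},
\begin{equation}\label{nest}
a_{i+1}(y)\le2a_i(z)\quad\text{if }|y-z|\le4^{-i-1}s(z).
\end{equation}

A {\bf test} $T$ is a finite list of triples $(c_j,v_j,u_j)$ with $\sum|c_j|\ls1$, $|v_j|\ls\theta$ and $\kappa\theta\le u_j\le32\kappa$, such that $\sum c_jQ(v_j)=0$ for all $Q\in\cQ$. For $0\le l\le3$ and $\rho>0$ put
$$T^l(y,\rho;F)=\sum_jc_j\sup_{B(y+\rho v_j,\ 2^{\pm l}u_j\rho)}(f-F),$$
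where $\pm$ is the sign of $c_j$. Tests have two properties.
\begin{enumerate}
\item[(a)] For $l\le2$ we have $T^l(y,\rho;F)\le T^{l+1}(\tilde y,\tilde\rho;F)$ if $|y-\tilde y|+|\rho-\tilde\rho|\le2c\rho$. This follows from inclusions of balls.
\item[(b)] Let $y,z$ be as in \eqref{nest}, and let the balls of the test lie in $B(z,4^{-i}s(z))$. Replacing $F_i^z$ by $F_{i+1}^y$ changes the test by at most $\theta^\nu a_i(z)$.
\end{enumerate}
For (b), note that the two models differ by $P+O(a_i(z)/\Lambda)$ with $P\in\cQ$, and $|P|\ls a_i(z)$ by Lemma~\ref{norming}. The test annihilates the values of $P$ at the centers of its balls. So the change is $\ls(\kappa+1/\Lambda)a_i(z)$.

\begin{claim}
Let $T$ be a test, $i\in\{0,3\}$, and $\eta\ge\theta^\nu$ a constant. The following holds for all $x$ outside a floored set, where $s=s(x)$. If
$$T^3(z,s;F^x_{i+3})\le\eta\,a_{i+3}(x)\quad\text{for some }z\in B(x,4^{-i-4}s),$$
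then
$$T^0(y,s;F_i^x)\le17\eta\,a_i(x)\quad\text{for all }y\in B(x,4^{-i-1}s).$$
\end{claim}

To see this, consider the definable sets
\begin{align*}
A^+&=\{y:T^1(y,s(y);F^y_{i+1})>8\eta\,a_{i+1}(y)\},\\
A^-&=\{z:T^2(z,s(z);F^z_{i+2})\le3\eta\,a_{i+2}(z)\}.
\end{align*}
We use (a), (b) and \eqref{nest} three times. First, a point $z$ as in the hypothesis lies in $A^-$. Second, a point $y$ violating the conclusion lies in $A^+$. Third, if $y$ is within $cs/2$ of a point of $A^-$, then $T^1(y,s(y);F^y_{i+1})\le7\eta\,a_{i+1}(y)$, so $y\notin A^+$. Thus if the implication fails at $x$, both sets come within $s$ of $x$, but not both within $cs/4$. Lemma~\ref{wall}(1) proves the claim.

We apply the claim to boundedly many tests, and fix $x$ outside the resulting floored sets.

\smallskip
{\it Step 1: the envelope hardly depends on the resolution.} Let $T$ consist of $(1,0,32\kappa)$ and $(-1,0,\kappa\theta)$, and take $i=3$ and $\eta=\theta^\nu$. Let $G_0(z)$ be the supremum of $f-F_6^x$ on $B(z,\kappa\theta s/8)$. The ball $B(z,256\kappa s)$ is covered by finitely many such small balls centered in it. So it contains a point at which $G_0$ is at least the supremum of $f-F_6^x$ on the whole ball.

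We can therefore start near $x$ with $G_0\ge-a_6(x)$. As long as the hypothesis of the claim fails at the current point, we can increase $G_0$ by more than $\eta a_6(x)$ in a step of length at most $256\kappa s$. Since $G_0\le a_6(x)$, this stops within $1+2/\eta$ steps, inside $B(x,4^{-7}s)$. The claim now gives
\begin{equation}\label{holes}
\sup_{B(y,32\kappa s)}(f-F_3^x)-\sup_{B(y,\kappa\theta s)}(f-F_3^x)\ls\theta^\nu a_3(x)\qquad(y\in B(x,4^{-4}s)).
\end{equation}
Let $G(y)$ be the supremum of $f-F_3^x$ on $B(y,\kappa s)$. Then $|G|\ls a_3(x)$ on $B(x,4^{-4}s)$.

\smallskip
{\it Step 2: the envelope is nearly a polynomial.} Choose a constant $\zeta\le\kappa/n$ with $\theta/\zeta$ an integer, and put $X=\zeta\mathbb Z\cap[-5\theta,5\theta]$. Let $L_6,\dots,L_{\nu+5}$ be the Lagrange polynomials for the nodes $6\theta,\dots,(\nu+5)\theta$. For a coordinate vector $e$ and $\tau\in X$, consider the two tests given by
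$$T^0(y,s;F_3^x)=\pm\Big(G(y+\tau se)-\sum_jL_j(\tau)G(y+j\theta se)\Big).$$
Put $w(u)=\max(0,1-4^{10}u^2)^{\nu+1}$ and $y_p=x+p\zeta se$ for $p\in\mathbb Z$. Rearranging a finite sum,
$$\sum_pw(p\zeta)\,T^0(y_p,s;F^x_3)=\pm\sum_pG(y_p)\Big(w(p\zeta-\tau)-\sum_jL_j(\tau)w(p\zeta-j\theta)\Big).$$
The bracket is an interpolation error of $w$, hence $O(\theta^\nu)$, and it is non-zero for $O(1/\zeta)$ indices. Also $\sum_pw(p\zeta)\gtrsim1/\zeta$. So at some $y_p\in B(x,4^{-5}s)$ we have $T^0\le C\theta^\nu a_3(x)$. By \eqref{holes}, the same holds for $T^3$ with a larger $C$.

The claim with $i=0$, followed by (b), shows that all these interpolation errors of $G$ are $O(\theta^\nu a_0(x))$, at every $y$ within $O(\theta s)$ of $x$. Let $Q\in\cQ$ interpolate $G$ on $x+s\{6\theta,\dots,(\nu+5)\theta\}^n$. Interpolating in one coordinate at a time gives $|G-Q|\ls\theta^\nu a_0(x)$ on the grid $x+sX^n$.

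Every point of $B(x,5\theta s)$ is within $\kappa s$ of this grid. Over such a distance $Q$ varies by $O(\kappa a_0(x)/\theta)$. So \eqref{holes} yields
$$\dev(f-F_3^x-Q;x,5\theta s,\kappa\theta s)\ls\theta^\nu a_0(x).$$

Finally let $2s\le r\le4s$ and $|y-x|\le\theta r/4$. Then $x\in B(y,\theta r)\subseteq B(x,5\theta s)$. Also $a_0(x)\le2a(y,r)$ by \eqref{mono}, and $\mu(y,\theta r)\le\theta^{\nu+1}\mu(y,r)$. Hence $a(y,\theta r)\ls\theta^\nu a(y,r)$. For small $\theta$ this says that $B(y,r)$ is calm.
\end{proof}

\subsection{Calm balls produce jets}
Write $\nu=\ell+3$. Consider a ball $B(x_0,\varrho)\subseteq B_{x_0}$ with $\varrho\gtrsim\delta(x_0)$, and a definable function $r_0$ on it with $\varrho\ls r_0\le\lambda\varrho/200$. Define
\begin{equation}\label{stop}
b(y)=\tfrac2\lambda\sup\{r\le r_0(y):B(y,r)\text{ is not calm}\},\qquad t(x)=\inf_y\big(b(y)+|x-y|\big).
\end{equation}
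Then $t\le b\le\varrho/100$, so only points $y$ within $\varrho/100$ of $x$ matter. For $r>t(x)$ let $F_{x,r}=\Theta(x,\cdot)+Q_{x,r}$ be the best model for $(x,r,2\kappa r)$. Put
$$Q_x=T_x^\ell Q_{x,2t(x)}\ \text{ if }t(x)>0,\qquad Q_x=\lim_{r\to0}T^\ell_xQ_{x,r}\ \text{ if }t(x)=0,$$
and $F_x=\Theta(x,\cdot)+Q_x$. These definitions do not involve $x_0$ or $E$. In estimates we take $\varrho$ as the unit of length and \emph{suppress a factor $E(x_0)$ on the right.}

\begin{lemma}\label{descent}
For $x,y\in B(x_0,1/4)$ the limit above exists, $\|F_x-f_{x_0}\|_{N-1;x_0,1}\ls1$, and
\begin{equation}\label{jets}
|\partial^\alpha(F_x-F_y)(x)|\ls\big(|x-y|+t(x)+t(y)\big)^{\ell+1-|\alpha|}\qquad(|\alpha|\le\ell).
\end{equation}
\end{lemma}
\begin{proof}
All amplitudes inside $B(x_0,1)$ are $\ls1$. For $b(y)<r\le\theta r_0(y)$, calmness shows that $a(y,r)/r^{\ell+2}$ is at most its value at $r/\theta$. So this ratio never exceeds its supremum on $[\theta r_0(y),r_0(y)]$: otherwise, take a counterexample $r$ larger than $\theta$ times the supremum of all counterexamples. Hence $a(y,r)\ls r^{\ell+2}$ for $r>b(y)$.

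If $t(x)<r\le1/4$, choose $y$ with $b(y)+|x-y|<r$. Then $a(x,r,2\kappa r)\le2a(y,2r)\ls r^{\ell+2}$. By Lemma~\ref{norming}, $\partial^\alpha Q_{x,r}(x)$ changes by $O(r^{\ell+2-|\alpha|})$ when $r$ changes by a factor at most $2$. At $r=1/4$, the coefficients of $Q_{x,r}-f(x)$ are $O(1)$.

Now apply Lemma~\ref{sum}. The derivatives of order $\le\ell+1$ change by $O(r^{\ell+2-|\alpha|})$ in total below the radius $r$, and those of higher order are $O(r^{\ell+1-|\alpha|})$. This gives the limit, the bound $\|F_{x,r}-F_x\|_{\ell;x,r}\ls r^{\ell+1}$, and the first estimate.

Finally let $|x-y|+t(x)+t(y)\le r\le1/16$ with $r>0$. Lemma~\ref{norming} and Taylor's formula for $\Theta(x,\cdot)-\Theta(y,\cdot)$ give $\|F_{x,4r}-F_{y,2r}\|_{\ell;y,2r}\ls r^{\ell+2}$, and \eqref{jets} follows. For larger distances \eqref{jets} follows from the first estimate.
\end{proof}

\section{Proof of Theorem~\ref{C}}\label{S4}

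\subsection{Smoothing above a floor}
We keep the setting of Lemma~\ref{descent}, with $\ell=2m$. Let $V$ be the space of polynomials on $R^n$ of degree $\le\ell$. Let $N_1$ be the class required by Proposition~\ref{main} in dimension $n-1$, for order $m$ and values in $V$. Assume $N\ge N_1+3m+4$.

Suppose $t(x)\ls\rho\ls1$, and let $h$ be a definable function with $\|h-x_e\|_{N_1;x',\rho}\ls\rho$. Put $z(y')=(y',h(y'))$, and assume that $x$ and the points $z(y')$ lie in $B(x_0,1/4)$.

\begin{lemma}\label{trace}
There are definable $C^m$ functions $\gamma_\alpha$ on $B(x',\rho/2)$, for $|\alpha|\le m$, with
$$\|\gamma_\alpha-(\partial^\alpha F_x)\circ z\|_{m;x',\rho/2}\ls\rho^{\ell+1-|\alpha|}.$$
The value $\gamma_\alpha(y')$ depends only on $\Theta$ near $(z(y'),z(y'))$ and on $z$, $t\circ z$ and $Q_z$ on $B(y',\rho/10)$.
\end{lemma}
\begin{proof}
Let $\tau=c\,t\circ z$, with a constant $c$ so small that $\tau$ is $\frac12$-Lipschitz and at most $\rho/10$. We form a $V$-valued datum with gauge $\tau$:
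\begin{gather*}
|Q|_{y'}^2=\sum_\alpha\tau(y')^{2|\alpha|}|\partial^\alpha Q(z(y'))|^2,\qquad f^\flat(y')=Q_{z(y')},\\
\Theta^\flat(y',w')=T^\ell_{z(w')}\big[\Theta(z(y'),\cdot)-\Theta(z(w'),\cdot)\big].
\end{gather*}
Its distortion is bounded. We claim that $E^\flat\ls\tau^{\ell+1}$. First, $f^\flat(w')-f^\flat_{y'}(w')=T^\ell_{z(w')}(F_{z(w')}-F_{z(y')})$, and \eqref{jets} applies.

Next, for $|\beta|\ge1$ we have $\partial_{y'}^\beta\Theta^\flat=T^\ell_{z(w')}u$ with $u=\partial^\beta_{y'}\Theta(z(y'),\cdot)$. The derivatives of $u$ of positive order are $\ls\tau^{-|\beta|}$. Subtracting $T^\ell_{z(y')}u$ from $u$ does not change the $w'$-derivatives of $T^\ell_{z(w')}u$. After this subtraction, the derivatives of $u$ of order $j$ are $\ls\tau^{\ell+1-j-|\beta|}$ within $O(\tau)$ of $z(y')$. By the chain rule each $w'$-derivative then costs a factor $O(1/\tau)$. This proves the claim.

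Let $\hat Q$ be the output of Proposition~\ref{main} on $\{\tau>0\}$, and put $\hat Q=f^\flat$ on $\{\tau=0\}$. Define
$$\gamma_\alpha(w')=\partial^\alpha\big[\Theta(z(w'),\cdot)+\hat Q(w')\big](z(w')).$$
Then $\gamma_\alpha(w')-\partial^\alpha F_{z(y')}(z(w'))$ is the $\alpha$-th derivative at $z(w')$ of the polynomial $\hat Q(w')-f^\flat_{y'}(w')$. Where $\tau(y')>0$, its $\beta$-th derivative at $w'=y'$ is therefore $\ls\tau^{\ell+1-|\alpha|-|\beta|}$ for $|\beta|\le m$.

By \eqref{jets} and the chain rule, the $\beta$-th derivatives at $y'$ of $(\partial^\alpha F_{z(y')})\circ z$ and $(\partial^\alpha F_{z(w')})\circ z$ differ by $O\big((|y'-w'|+\tau(w'))^{\ell+1-|\alpha|-|\beta|}\big)$. Since $\ell+1-|\alpha|>m$, Lemma~\ref{limit} shows that $\gamma_\alpha$ is $C^m$ across $\{\tau=0\}$. Comparing $F_{z(y')}$ with $F_x$ in the same way gives the estimate.
\end{proof}

With $z=z(y')$, now put
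\begin{equation}\label{lift}
g(y)=\Theta(z,y)+\sum_{|\alpha|\le m}\big(\gamma_\alpha(y')-\partial_2^\alpha\Theta(z,z)\big)\frac{(y-z)^\alpha}{\alpha!}.
\end{equation}

\begin{lemma}\label{above}
If $B(x,\rho)\subseteq B(x_0,1)$, then $\|g-F_x\|_{m;x,\rho/2}\ls\rho^{m+1}$.
\end{lemma}
\begin{proof}
With $u_z=\Theta(z,\cdot)-F_x$ we have
$$(g-F_x)(y)=\sum_{|\alpha|\le m}\big(\gamma_\alpha(y')-\partial^\alpha F_x(z)\big)\frac{(y-z)^\alpha}{\alpha!}+(u_z-T_z^mu_z)(y).$$
Lemma~\ref{trace} bounds the sum. In the last term we may replace $u_z$ by $\tilde u_z=u_z-T_x^mu_z$. By Lemma~\ref{descent} and the bound on mixed derivatives, $|\partial_z^\alpha\partial_w^\beta\tilde u_z(w)|\ls\rho^{m+1-|\beta|}$ for $z,w$ within $O(\rho)$ of $x$, $|\alpha|\le m$ and $|\beta|\le2m$. The chain rule finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{main}}\label{S4.2}
By Lemma~\ref{scalar} we consider a scalar datum. Take $\ell,N_1,N$ as above, and $\nu=\ell+3$. Define $b$, $t$ and $F_x$ on $\Omega$ using \eqref{stop} with $r_0=c_0\delta$, and put $b=t=0$ off $\Omega$. Then $t$ is a gauge and $t\le2c_0\delta/\lambda$.

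The constants of the floors below do not depend on $c_0$. We choose the constant $c_0$ last, so small that every construction at $x$ takes place in $B(x,\delta(x)/100)$. This makes the resulting rule local.

\begin{claim}
The set $\{t>0\}$ is floored.
\end{claim}

Let $c_1=\theta\lambda/32$. Suppose first that $b(y)\le2t(x)$ for some $y\in B(x,c_1t(x))$. Since $b(y)\ge t(x)/2$, some $B(y,r)$ with $\lambda t(x)/8\le r\le\lambda t(x)$ is not calm, and $|y-x|\le\theta r/4$. These points $x$ form a floored set by Proposition~\ref{rough}.

At the other points, Lemma~\ref{depth} applies with $c=c_1$ and $\rho=t(x)$. So it suffices to fix $e$ and treat the set $U$ of those among them with $\Delta_e(x)\le\frac43t(x)$. Put
$$p(y)=y_e-\min(\Delta_e(y),2t(y)).$$
For $x\in U$ we have $p(y)=\varphi(y')$ on $B(x,\varrho')$, where $\varrho'=t(x)/20L$ and $\varphi$ is $L$-Lipschitz. We must smooth $\varphi$ in a way which does not depend on $x_e$, although $t(x)$ does.

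To do so we use Section~\ref{S3} a second time, now for $p$, with $\Theta=0$ and $\ell'=2N_1$. Let $\theta'$ and $\lambda'$ be the corresponding constants. Choose a constant $\eps_1\le\lambda'/4000L$, and put
$$r_1=\eps_1t(x)/2,\qquad\rho_1=\theta'r_1/100,\qquad\eps_2=\lambda'\theta'\eps_1/400.$$
By Proposition~\ref{rough}, after removing a floored set from $U$ we may assume:
\begin{equation}\label{calm}
B(y,r)\text{ is calm for }p\text{ if }x\in U,\ \ \eps_2t(x)\le r\le2r_1,\ \ |y-x|\le\theta'r/4.
\end{equation}
Fix $x\in U$ and let $\bar x=(x',0)$. Apply Lemma~\ref{descent} to the function $y\mapsto\varphi(y')$ on $B(\bar x,\varrho')$, with the constant function $r_1$ in place of $r_0$. Call the resulting objects $\bar b$, $\bar t$, $\bar F$. Calmness is invariant under translation. So \eqref{calm} has two consequences:
\begin{itemize}
\item $\bar b(\bar x)\le\rho_1$, whence $\bar t\le2\rho_1$ on $B(\bar x,\rho_1)$;
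\item on $B(\bar x,12\rho_1)$, the function $\bar b$ does not change if $r_1$ is replaced by any element of $[r_1/2,2r_1]$.
\end{itemize}
Hence $\bar t$ and $\bar F$ on $B(\bar x,\rho_1)$ do not change under this replacement either.

Now apply Lemma~\ref{trace} to $\bar F$, with order $N_1$, radius $\rho_1$, and the flat hypersurface $\{y_e=0\}$. In the original units, the resulting function $\gamma_0$ satisfies $\|\gamma_0-\varphi(x')\|_{N_1;x',\rho_1/2}\ls t(x)$. Suppose a point $y$ lies in $B(x,\rho_1/4)$ for two choices of $x\in U$. The two functions $\varphi$ agree on $B(y',\varrho'/4)$, and the two values of $r_1$ differ by a factor less than $2$. So the two values $\gamma_0(y')$ agree. Since $|\varphi(x')-x_e|\le2t(x)$, the function $h(y)=\gamma_0(y')$ is a floor for $U$. The claim is proved.

\smallskip
Let $U_1,\dots,U_J$ be sets with floors which cover $\{t>0\}$. For each $j$, formula \eqref{lift} defines a function $g_j$ on $\bigcup_{x\in U_j}B(x,ct(x))$, for a small constant $c$. It is well defined by the last sentence of Lemma~\ref{trace}. Take cutoffs $\chi_j$ from Lemma~\ref{wall}(2) for the set $U_j$ and the gauge $ct$. Put
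$$g=\frac{\sum_j\chi_jg_j}{\sum_j\chi_j}\ \text{ on }\{t>0\},\qquad g(x)=F_x(x)\ \text{ on }\Omega\cap\{t=0\}.$$
Fix $x_0\in\Omega$ and take $\varrho=\delta(x_0)/2$. Lemma~\ref{above} and \eqref{jets} give $|\partial^\alpha(g-F_y)(y)|\ls t(y)^{m+1-|\alpha|}$ for $y$ near $x_0$ with $t(y)>0$. By \eqref{jets} and Lemma~\ref{limit}, $g$ is $C^m$, and this estimate holds on $\{t=0\}$ as well. Taking $y=x_0$ and using the first estimate of Lemma~\ref{descent}, we obtain \eqref{goal}. \qed

\begin{proof}[Proof of Theorem~\ref{C}]
Let $P_x$ be the least best uniform approximation to $f$ on $B(x,\delta(x)/4)$ by polynomials of degree $\le m$. Apply Proposition~\ref{main} to $x\mapsto P_x$, with gauge $\delta/4$, $\Theta=0$, and norms $|Q|_x^2=\sum_\alpha\delta(x)^{2|\alpha|}|\partial^\alpha Q(x)|^2$. Call the output $\hat P$, and put $g(x)=\hat P(x)(x)$. For any $P$ and any $y\in B(x,\delta(x)/4)$ we have $|P_y-P|_x\ls\sup_{B_x}|f-P|$. So \eqref{goal} and Leibniz's rule give the theorem.
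\end{proof}

\subsection{Applications}

\begin{corollary}\label{zero}
For every gauge $\delta$ there is a definable $C^m$ function $\hat\delta$ on $\{\delta>0\}$ with $\delta/2\le\hat\delta\le2\delta$ and $|\partial^\alpha\hat\delta|\ls\delta^{1-|\alpha|}$ for $|\alpha|\le m$. Every closed definable set is the zero set of a definable $C^m$ function.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{C} to $f=\delta$, with gauge $c\delta$ for a small constant $c$, and take $P=\delta(x)$. For the second statement let $\delta$ be the distance to the set, and extend $\hat\delta^{m+1}$ by zero.
\end{proof}

\begin{corollary}[Whitney's extension theorem]
Let $Z$ be closed and definable. Let $(P_z)_{z\in Z}$ be a definable family in $\cP$ with $\partial^\alpha(P_y-P_z)(y)=o(|y-z|^{m-|\alpha|})$ for $|\alpha|\le m$, as $y,z$ tend to any one point of $Z$. Then there is a definable $C^m$ map $F$ with $J_zF=P_z$ on $Z$.
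\end{corollary}
\begin{proof}
Let $\pi(x)$ be the least nearest point to $x$ in $Z$. Apply Theorem~\ref{C} to the components of $f(x)=P_{\pi(x)}(x)$, with gauge $\dist(\cdot,Z)/2$ and $P=P_{\pi(x)}$. Then use Lemma~\ref{limit}.
\end{proof}

\section{Proof of Theorem~\ref{A}}\label{S5}

\subsection{Fields of jets}
For $P\in\cP$ and $r,\rho>0$ put
$$|P|_{x,r}=\frac{\big(\sum_\alpha r^{2|\alpha|}|\partial^\alpha P(x)|^2\big)^{1/2}}{r^m\omega(r)},\qquad\omega_r(\rho)=\min\Big(\omega(\rho),\ \frac{\rho\,\omega(r)}r\Big).$$
As $r$ decreases, both $|P|_{x,r}$ and $\omega_r$ increase. The norm changes by a bounded factor if $r$ does, or if $x$ moves by $O(r)$.

For a positive function $\eta$, a family $(P_y)$ is an {\bf $\eta$-field} if $|P_y-P_z|_{y,\rho}\le\eta(\rho)/\omega(\rho)$ whenever $\rho=|y-z|>0$. By Taylor's formula, the jets of a definable map of norm $\ls1$ form an $O(\omega)$-field. Conversely, an $O(\omega)$-field on all of $R^n$ consists of the jets of the $C^m$ map $y\mapsto P_y(y)$. If $0<\rho=|y-z|\le r$ and $\|\chi\|_{m+1;y,2r}\ls1$, then Taylor's formula for $\chi P$ gives
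\begin{equation}\label{product}
|J_y(\chi P)-J_z(\chi P')|_{y,\rho}\ls|P-P'|_{y,\rho}+|P|_{y,r}\,\frac{\omega_r(\rho)}{\omega(\rho)}.
\end{equation}

Theorem~\ref{C} enters through the next lemma.

\begin{lemma}\label{thick}
Let $S$, $d\colon S\to R^{\ge0}$ and $(P_y)_{y\in S}$ be definable, with $|P_y-P_z|_{y,r}\ls1$ for $r>|y-z|+d(y)+d(z)$. Then there is a definable $G$ whose jets form an $O(\omega)$-field on $R^n$, with $|J_yG-P_y|_{y,r}\ls1$ for $y\in S$ and $r>d(y)$.
\end{lemma}
\begin{proof}
We may assume $S\neq\emptyset$. Let $t(x)=\inf_{y\in S}(d(y)+|x-y|)$. For $s>t(x)$, consider the $P$ with $|P-P_y|_{x,r}\le C$ whenever $r>\max(s,d(y)+|x-y|)$. For a suitable constant $C$ they form a non-empty closed bounded set, which shrinks with $s$. Let $\tilde P_x$ be the least common point of these sets. Then $|\tilde P_x-\tilde P_y|_{x,r}\ls1$ for $r>|x-y|+t(x)+t(y)$.

Apply Theorem~\ref{C}, with order $m+1$ and gauge $t/2$, to the components of $x\mapsto\tilde P_x(x)$. The result $g$ satisfies $|\partial^\alpha(g-\tilde P_x)(x)|\ls t(x)^{m-|\alpha|}\omega(t(x))$ for $|\alpha|\le m+1$. Take the jets of $g$ on $\{t>0\}$, and $\tilde P_x$ on $\{t=0\}$. This is an $O(\omega)$-field. Indeed, for $|x-y|\ge t(x)/4$ use the estimate on $\tilde P$, and otherwise use Taylor's formula and $\omega_r\le\omega$.
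\end{proof}

Let $\Gamma_k(x;\eta)$ be the set of $P$ such that for all $y_1,\dots,y_k$ there is an $\eta$-field on $\{x,y_1,\dots,y_k\}$ with $P_x=P$ and $P_y\in H(y)$ throughout. Define $\sigma_k(x;\eta)$ in the same way with $I$ in place of $H$. These sets are definable, closed and convex, and they decrease with $k$. The set $\sigma_k$ is symmetric, $\sigma_k(x;C\eta)=C\sigma_k(x;\eta)$, and
$$\Gamma_k(x;\eta)+\sigma_k(x;\eta')\subseteq\Gamma_k(x;\eta+\eta'),\qquad\Gamma_k(x;\eta)-\Gamma_k(x;\eta')\subseteq\sigma_k(x;\eta+\eta').$$
Put $k^*=(1+\dim\cP)k+1$.

\begin{lemma}\label{move}\mbox{}
\begin{enumerate}
\item If $P\in\Gamma_{k^*}(x;\eta)$ and $\rho=|x-y|>0$, there is $P'\in\Gamma_k(y;\eta)$ with $|P-P'|_{x,r}\le\eta(\rho)/\omega(r)$ for all $r\ge\rho$. The same holds for $\sigma$.
\item Let $\eta=\eps\omega+A\omega_r$ with $\eps\le1\le A$. Let $P\in\sigma_k(x;\eta)$ with $|P|_{x,r}\le1$, and let $\chi$ be a polynomial with $\|\chi\|_{m+1;x,r}\ls1$. Then $J_x(\chi P)\in C\sigma_k(x;\eta)$, with $C$ independent of $\eps$ and $A$.
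\end{enumerate}
\end{lemma}
\begin{proof}
(1) For each $y_1,\dots,y_k$, consider the values at $y$ of the admissible $\eta$-fields on $\{x,y,y_1,\dots,y_k\}$ with $P_x=P$. These sets are closed, bounded and convex, and any $1+\dim\cP$ of them meet. The definable Helly theorem gives $P'$.

(2) Multiply $\chi$ by a piecewise polynomial bump function which equals $1$ near $x$ and is supported in $B(x,r)$. Given an admissible field $(P_y)$, consider $(J_y(\chi P_y))$. On $B(x,2r)$ we have $|P_y|_{y,r}\ls A$. For pairs at distance $\rho\le r$, use \eqref{product}. For $\rho\ge r$, each of the two jets has norm $\ls A$, and $\omega_r(\rho)=\omega(\rho)$.
\end{proof}

\subsection{Labels}
The numbers $r^{|\alpha|}\partial^\alpha P_i(x)$ are orthogonal coordinates for $|\cdot|_{x,r}$. A {\bf label} is a set $\cA$ of indices $(\alpha,i)$. Its {\bf weight} is
$$\wt\cA=(1+m\dim\cP)\,|\cA|+\sum_{(\alpha,i)\in\cA}(m-|\alpha|).$$
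So a label with more elements has larger weight. We call $\cA$ {\bf monotone} if $(\alpha,i)\in\cA$ and $|\alpha+\beta|\le m$ imply $(\alpha+\beta,i)\in\cA$. In that case the subspace $U_\cA$ on which the $\cA$-coordinates vanish is closed under differentiation. Hence it depends neither on $x$ nor on $r$.

For a subspace $W\subseteq\cP$ and $|\cA|=\dim W$, let $v_\cA$ be the absolute value of the corresponding Pl\"ucker coordinate of $W$ at $(x,r)$, normalized so that the largest is $1$. The {\bf rank} of $W$ at $(x,r)$ is the largest weight of a label with $v_\cA=1$. As a function of $r$,
\begin{equation}\label{ratio}
v_\cB/v_\cA\ \text{ is proportional to }\ r^{\wt\cA-\wt\cB}.
\end{equation}
So the rank does not decrease when $r$ decreases. For monotone $\cA$, Cramer's rule shows that $v_\cA\gtrsim1$ if and only if $|P|_{x,r}\ls\dist(P,U_\cA)$ on $W$, the distance being taken in $|\cdot|_{x,r}$. We then say that $W$ is {\bf transversal} to $U_\cA$ at $(x,r)$.

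\begin{lemma}\label{label}
There is a constant $c_2$ with the following property. Suppose $J_x((\cdot-x)_iP/r)$ is within $c_2$ of $W$ for all $i$ and all $P$ in the unit ball of $W$, in the norm $|\cdot|_{x,r}$. Then $v_\cA\ge c_2$ for some monotone $\cA$ whose weight is at least the rank of $W$.
\end{lemma}
\begin{proof}
We may take $x=0$ and $r=1$. By Tarski's transfer principle we may take $R=\R$. Counterexamples with $c_2\to0$ have a subsequence with a common label $\cB$ realizing the rank, and converging to a subspace $W$. This $W$ is closed under multiplication by the variables, and $v_\cB(W)\ne0$.

Order the monomials by degree, then lexicographically, then by component. Let $\cA$ be the set of least monomials of the non-zero elements of $W$. Then $\cA$ is monotone and $v_\cA(W)\ne0$. The number of elements of $\cA$ of degree $\le j$ is the dimension of the truncation of $W$ to degree $j$. So it is at least the corresponding number for $\cB$. Thus $\wt\cA\ge\wt\cB$, and $\cA$ works for all late terms of the subsequence, a contradiction.
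\end{proof}

\subsection{The induction}
Let $J$ exceed all weights. Put $k_J=0$, $k_j=k_{j+1}^{**}$ and $k=k_0^*$. We choose a large constant $A$, and then a constant $\eps$ such that $\eps A^J$ is small. Call $W$ {\bf $j$-free} at $(x,r)$ if its unit ball for $|\cdot|_{x,r}$ lies in $A^j\sigma_{k_j}(x;\eps\omega+\omega_r)$. This property persists when $r$ decreases. Put
$$d_j(x)=\sup\{r\le1:\text{some $j$-free subspace at $(x,r)$ has rank}\ge j\}.$$
Then $d_0=1$ and $d_J=0$. We prove for $j\le J$:
\begin{itemize}
\item[$(*)_j$] There is a definable $G$ with $\|G\|_{m,\omega}\ls1$ such that for all $x$ and $r>d_j(x)$, some $P\in\Gamma_{k_j}(x;O(\omega))$ satisfies $|P-J_xG|_{x,r}\ls1$.
\end{itemize}
For $j=0$ take $G=0$; the hypothesis of Theorem~\ref{A} and the definable Helly theorem provide $P$. Since $H(x)$ is closed, $(*)_J$ proves the theorem. So assume $(*)_j$, and write $\Gamma,\sigma$ for $\Gamma_{k_{j+1}},\sigma_{k_{j+1}}$.

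Let $\delta(x)=\frac12\inf_y(d_j(y)+|x-y|)$. By Lemma~\ref{move}(1),
\begin{equation}\label{near}
\text{for positive }r\ge\delta(x),\text{ some }P\in\Gamma_{k_{j+1}^*}(x;O(\omega))\text{ has }|P-J_xG|_{x,r}\ls1.
\end{equation}
So $G$ needs improvement only on $Y=\{d_{j+1}<\delta\}$.

\smallskip
{\it Step 1: labels on $Y$.} Let $x\in Y$ and $r=\delta(x)$. As $r<d_j(x)$, there is a $j$-free $W$ of rank $\ge j$ at $(x,r)$. It satisfies the hypothesis of Lemma~\ref{label}. Otherwise we adjoin an offending product to $W$. By Lemma~\ref{move}(2) this gives, for large $A$, a $(j+1)$-free space of larger dimension, contrary to $d_{j+1}(x)<r$.

So $Y$ is a union of definable sets $Y_\cA$, with $\cA$ monotone of weight $\ge j$, such that for $x\in Y_\cA$ some $j$-free $W$ has $v_\cA\ge c_2$ at $(x,\delta(x))$. Fix $\cA$. Put $U=U_\cA$ and $N_\cA=\bigcup_{x\in Y_\cA}B(x,\eps\delta(x))$.

\smallskip
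{\it Step 2: transversality.} Let $x\in Y_\cA$, $r=\delta(x)$ and $y\in B(x,\eps r)$. Move an orthonormal basis of $W$ to $y$ by Lemma~\ref{move}(1). Each vector changes by at most $2\eps A^j$ in $|\cdot|_{x,r}$. So the new span $W_y$ is transversal to $U$ at $(y,r)$, and its unit ball lies in $CA^j\sigma_{k^*_{j+1}}(y;\eps\omega+\omega_r)$. The constants here do not depend on $A$ or $\eps$. We claim:
\begin{equation}\label{thin}
|P|_{y,s}\ls1+\dist(P,U)\qquad\text{for }P\in\sigma(y;\omega)\text{ and }d_{j+1}(y)<s\le r.
\end{equation}
Indeed, $W_y$ is $(j+1)$-free at $(y,s)$, so its rank there is at most $j\le\wt\cA$. By \eqref{ratio}, it is still transversal to $U$ at $(y,s)$. Suppose $|P|_{y,s}\ge1/\eps$ and $\dist(P,U)\le c|P|_{y,s}$ for a small constant $c$. Then $P/|P|_{y,s}$ lies in $\sigma(y;\eps\omega)$ and has distance $\gtrsim1$ from $W_y$. For large $A$, the larger space $W_y+RP$ is then $(j+1)$-free at $(y,s)$. This contradicts $s>d_{j+1}(y)$.

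\smallskip
{\it Step 3: a better map on $N_\cA$.} Take $P$ from \eqref{near} at $y$, and subtract from it the $W_y$-component of $P-J_yG$ in $\cP=W_y\oplus U$. This shows that we can definably choose, for $y\in N_\cA$,
$$P_y^\cA\in\Gamma_{k^*_{j+1}}(y;O(\omega))\quad\text{with}\quad P^\cA_y-J_yG\in U,\quad|P^\cA_y-J_yG|_{y,\delta(y)}\ls1.$$
Let $d=\min(d_{j+1},\delta)$. We check that $|P^\cA_y-P^\cA_z|_{y,s}\ls1$ for $s>|y-z|+d(y)+d(z)$. If $s\ge\delta(y)/2$, compare both with the jets of $G$. Otherwise $d_{j+1}(y)<s<\delta(y)/2$. Move $P_z^\cA$ to $P'\in\Gamma(y;O(\omega))$, with $|P'-P_z^\cA|_{y,s}\ls1$. Then $P^\cA_y-P'\in\sigma(y;O(\omega))$, and
$$P_y^\cA-P'\equiv(J_yG-J_zG)+(P^\cA_z-P')\pmod U.$$
The right side has norm $\ls1$, so \eqref{thin} gives the bound.

Lemma~\ref{thick} now yields a definable $G_\cA$, whose jets form an $O(\omega)$-field, with $|J_yG_\cA-P_y^\cA|_{y,s}\ls1$ for $y\in N_\cA$ and $s>d(y)$. In particular $|J_y(G_\cA-G)|_{y,\delta(y)}\ls1$ on $N_\cA$.

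\smallskip
{\it Step 4: patching.} Take cutoffs of order $m+1$ from Lemma~\ref{wall}(2), for the sets $Y_\cA$ and the gauge $\eps\delta$. Order the labels, and multiply each cutoff by the product of $1-\chi$ over the earlier cutoffs $\chi$. This gives functions $\chi_\cA$ supported in $N_\cA$, with sum $1$ near each point of $Y$. Put
$$G'=G+\sum_\cA\chi_\cA(G_\cA-G),$$
where the sum is taken to be $0$ on $\{\delta=0\}$. The jets of each summand have norm $\ls1$ at scale $\delta$. This bounds their differences for $|y-z|\ge\max(\delta(y),\delta(z))/8$, and \eqref{product} handles closer pairs. Hence $\|G'\|_{m,\omega}\ls1$.

For $x\notin Y$, the property in $(*)_{j+1}$ follows from \eqref{near}. For $x\in Y_{\cA_0}$, sum over the labels with $x\in N_\cA$ and put
$$P=\sum_\cA J_x(\chi_\cA P_x^\cA)=P_x^{\cA_0}+\sum_\cA J_x\big(\chi_\cA(P_x^\cA-P_x^{\cA_0})\big).$$
By Lemma~\ref{move}(2), $P\in\Gamma(x;O(\omega))$. Also $J_xG'-P=\sum_\cA J_x(\chi_\cA(G_\cA-P^\cA_x))$ has norm $\ls1$ at every scale $s>d_{j+1}(x)$. This proves $(*)_{j+1}$, and Theorem~\ref{A}. \qed

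\section{Proof of Theorem~\ref{B}}\label{S6}

\subsection{A definable modulus}
Suppose $H$ has a definable section. After multiplying by a bump function, we may assume that it has bounded support. Its derivatives are then bounded and uniformly continuous, so its jets satisfy the condition in the theorem. For $R=\R$ the same holds for any section.

Conversely, assume the condition and fix $M$. Call a list $(\eps_i,r_i)_{i\le j}$ {\bf winning} if the condition holds with its first $j$ pairs of variables given these values. The empty list is winning. Winning is preserved when the $\eps_i$ increase or the $r_i$ decrease.

We construct increasing definable functions $\rho_j\colon(0,1]\to(0,1]$ such that $(\eps_i,\rho_j(\eps_i))_{i\le j}$ is winning whenever $1\ge\eps_1\ge\dots\ge\eps_j>0$. Start with $\rho_0=1$. Given $\rho_j$ and $\eps\in(0,1]$, let $X$ be the closed bounded set of tuples with $1\ge\eps_1\ge\dots\ge\eps_j\ge\eps$. Call $r>0$ {\bf safe} for a tuple if the list $(\eps_i,\rho_j(\eps_i/4))_{i\le j}$ followed by $(\eps,r)$ is winning.

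For a given tuple, the winning list $(\eps_i/2,\rho_j(\eps_i/2))_{i\le j}$ has a winning extension $(\eps,r)$. This $r$ is safe for all tuples within a factor $2$ of the given one. Now consider, for each $r$, the closure of the set of tuples in $X$ for which $r$ is not safe. These closures form a monotone family with no common point, so one of them is empty. Let $\rho_{j+1}(\eps)$ be the minimum of $\rho_j(\eps/4)$ and half the supremum of the $r\le1$ which are safe on all of $X$. This function has the required properties.

Put
$$\omega(s)=\inf_{0<\eps\le1}\big(\eps+s/\rho_l(\eps)\big).$$
Up to normalization, this is a definable modulus. If $\omega(s)\le1/2$, there is $\eps\le2\omega(s)$ with $s\le\rho_l(\eps)$. Given $S$, choose such an $\eps$ for each distance $s$ in $S$ with $\omega(s)\le1/2$. There are at most $l$ of these. List them in decreasing order, padded with ones. The resulting polynomials $P_y$ satisfy the $\omega$-estimate at these distances. The other distances are bounded below independently of $S$, and there the bound $M$ suffices.

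So the jets of a fixed non-zero scalar multiple of $H$ satisfy the hypothesis of Theorem~\ref{A}. Only the jets of the maps $F_S$ on $S$ were used in its proof. Hence $H$ has a definable section, with bounded derivatives. \qed

\subsection{Expansions of the real field}
\begin{proof}[Proof of the corollary in the introduction]
If $H(x)=\cP$ outside a bounded set, we have just proved the statement. In general, let $H_T$ agree with $H$ on $B(0,T)$ and equal $\cP$ elsewhere. The construction above is uniform, once $M$ is chosen as one plus the infimum of its admissible values. So there is a definable family of sections $F_T$ of $H_T$ with finite $C^m$ norms. The function $M(T)=1+\inf_{T'\ge T}\|F_{T'}\|_{C^m}$ is definable and increasing. An ordinary partition of unity on annuli now gives a section $F$ of $H$, perhaps not definable, with $|\partial^\alpha F(x)|\ls M(|x|+4)$.

Let $\psi\colon B(0,1)\to\R^n$ be a smooth semialgebraic diffeomorphism. The derivatives of $F\circ\psi$ at $u$ are bounded by an increasing definable function $M'(|u|)\ge1$. Let $\delta$ be the largest gauge which vanishes off the ball and is at most $(1-|u|)^{m+1}/M'(|u|)$ on it. It is positive on the ball. Put $\phi=\hat\delta^{m+1}$, with $\hat\delta$ from Corollary~\ref{zero}.

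By Lemma~\ref{limit}, the map $\phi\cdot(F\circ\psi)$, extended by zero, is $C^m$. It is a section of the definable bundle which equals $\{J_u(\phi\cdot(P\circ\psi)):P\in H(\psi(u))\}$ on the ball and $\cP$ elsewhere. So this bundle has a definable section $F'$. Then $(F'/\phi)\circ\psi^{-1}$ is a definable section of $H$.
\end{proof}

The partition of unity on annuli is the only step which needs $R=\R$. We leave open:

\begin{question}
In an arbitrary definably complete field, suppose that each $H_T$ has a definable section. Does $H$ have a definable section?
\end{question}

\end{document}
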